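\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{assump}[equation]{Assumption}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\TT}{\mathbf T}
\newcommand{\E}{\mathbf E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\title[Scaling and Saturation for Thermal Quantum Fields]{Scaling and Saturation for Thermal Quantum Fields with Applications to Return to Equilibrium in the $P(\phi)_2$ Model}
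\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We develop an analogue of the scaling and saturation method of geometric control theory for thermal states of quantum fields in one space dimension. The method is applied to the $P(\phi)_2$ model without spatial cutoff. For every interaction polynomial that is bounded below and every positive temperature, we prove that the Liouvillean has a simple eigenvalue at zero and otherwise purely absolutely continuous spectrum. In particular the thermal state is mixing and every normal state returns to equilibrium. We also obtain an algebraic rate of decay for time correlations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to prove return to equilibrium for an interacting, translation invariant quantum field. The problem, formulated by Robinson \cite{Rob}, is to show that an infinite quantum system relaxes back to its thermal state after a local disturbance, under its own reversible dynamics. Equivalently, the thermal state should be mixing in time. Decay of time correlations is a standing hypothesis in much of quantum statistical mechanics, for instance in the derivation of the KMS condition from stability \cite{HKT}.

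The existing proofs rely on a free dynamics which carries the disturbance away. They cover quasi-free systems \cite{BR}, Fermi gases with a weak and spatially localized interaction \cite{BM}, and small systems coupled to free reservoirs \cite{JP,BFS}. When the interaction acts throughout space, no such comparison dynamics is available. The basic relativistic example is the $P(\phi)_2$ model, the quantization of
\begin{equation}\label{eq:nlw}
\partial_t^2\phi-\partial_x^2\phi+m^2\phi+P'(\phi)=0,\qquad x\in\R .
\end{equation}
Its thermal state was constructed by H{\o}egh-Krohn in 1974 \cite{HK}; see also \cite{GeJ,JR}. This state is known to cluster in space. To our knowledge, not even ergodicity in time was known for any $P$ of degree four or more, at any positive temperature.

The closest earlier result is due to J\"akel, Narnhofer and Wreszinski \cite{JNW}. Following an idea of Narnhofer and Thirring \cite{NT}, they use boosts to produce invariant states, arbitrarily close to the thermal $P(\phi)_2$ state, in which the evolution is weakly asymptotically abelian. This does not decide the question for the thermal state itself. For general quantum lattice models, Doyon \cite{Doy} and Ampelogiannis and Doyon \cite{AD} prove that Ces\`aro means of correlations vanish along almost every ray $x=vt$. Their exceptional set may contain $v=0$.

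Our main result, Theorem~\ref{thm:main}, settles the problem for $P(\phi)_2$ with no restriction on the coupling or the temperature. If $\omega$ is the thermal state and $\alpha_t$ is the time evolution, then
\[
\lim_{|t|\to\infty}\sigma(\alpha_t(B))=\omega(B)
\]
for every observable $B$ and every state $\sigma$ that is normal with respect to $\omega$. More strongly, the generator of the evolution has purely absolutely continuous spectrum on the orthogonal complement of the thermal vector.

The strategy resembles that in the work of Glatt-Holtz, Herzog and Mattingly \cite{GHM}, which extends the method of Jurdjevic and Kupka \cite{JK} to infinite dimensions. There, a composition of flows with a large parameter isolates a Lie bracket, the limiting direction is adjoined to the system, and a density condition finishes the argument. Here the bracket is that of the time evolution with a Lorentz boost, and the new direction is space translation. We borrow the terminology for this scheme from \cite{GHM}, and none of its theorems. Two further ingredients have well known ancestors. Localized boost generators were introduced for $P(\phi)_2$ by Cannon and Jaffe \cite{CJ} and Rosen \cite{Ros}. Bounding the effect of a slowly varying symmetry transformation by a double commutator is the mechanism of the Mermin--Wagner theorem \cite{MW}.

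The paper is arranged as follows. Section~\ref{sec:heur} explains the argument formally. Section~\ref{sec:sat} derives the spectral result from two scaling bounds in an abstract setting, and Section~\ref{sec:app} draws the consequences for return to equilibrium. In Section~\ref{sec:model} we prove the scaling bounds for $P(\phi)_2$. The a priori estimates and the thermodynamic limit are treated in the appendices.

\section{Heuristics and Outline of the Method}\label{sec:heur}

This section is formal and is not used in the proofs. Let $h(x)$ be the energy density of \eqref{eq:nlw}, so that $H=\int h$ generates $\alpha_t$. Let $\tau_a=e^{a\partial}$ denote translation in space.

\subsection{The Scaling}
Boosts are generated by $\delta=i[K,\cdot\,]$, where $K=\int xh(x)\,dx$. In a relativistic theory the energy current equals the momentum density, so $i[H,K]$ is the total momentum. Hence $\delta\alpha_t=\alpha_t(\delta+t\partial)$, and
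\begin{equation}\label{eq:scaling}
\alpha_{-t}\,e^{(a/t)\delta}\,\alpha_t=e^{a\partial+(a/t)\delta}\longrightarrow\tau_a\qquad\text{as }|t|\to\infty .
\end{equation}
Thus a boost of size $a/t$, seen after time $t$, is a translation by $a$.

Boosts do not preserve thermal states \cite{Oji}. However, only the part of $K$ inside the light cone matters in \eqref{eq:scaling}. We may therefore replace $x$ by a function $f$ that equals $x$ for $|x|\lesssim|t|$ and then returns slowly to zero. A boost of size $\theta$, localized in this way, performs work of order $\theta^2\int f'^2\sim\theta^2|t|$. For $\theta=a/t$ this tends to zero, so the thermal state barely changes. We are led to expect that
\begin{equation}\label{eq:expect}
\omega(A\,\alpha_t\tau_a(B))-\omega(A\,\alpha_t(B))=O(|a|\,|t|^{-1/2}).
\end{equation}

\subsection{Saturation and Iteration}
By \eqref{eq:expect}, translations may be inserted freely into any long time limit of the dynamics. Clustering in space then forces mixing in time. This step resembles the Mautner phenomenon in the proof of the Howe--Moore theorem \cite{HM}.

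The rate in \eqref{eq:expect} just fails to be square integrable, so it does not exclude singular continuous spectrum. We therefore apply the scaling a second time, to time averages of $\tau_1B-B$. The first application shows that these averages are small. This gain makes the correlations of second differences square integrable, and second differences span a dense subspace.

\section{Saturation for Thermal States}\label{sec:sat}

\subsection{General Notions}
\begin{definition}
A \emph{thermal system} at inverse temperature $\beta>0$ consists of a unital $*$-algebra $\cD$ of bounded operators on a Hilbert space, a cyclic unit vector $\Omega$, and commuting strongly continuous unitary groups $e^{itL}$ and $U_a$ fixing $\Omega$, with the following properties.
\begin{itemize}
\item[(i)] The maps $\alpha_t(B)=e^{itL}Be^{-itL}$ and $\tau_a(B)=U_aBU_a^*$ preserve $\cD$.
\item[(ii)] The state $\omega=\langle\Omega,\cdot\,\Omega\rangle$ satisfies the KMS condition. That is, for $A,B\in\cD$ the function $\omega(A\alpha_t(B))$ has a bounded continuous extension to $0\le\operatorname{Im}t\le\beta$, analytic in the interior, whose value at $t+i\beta$ is $\omega(\alpha_t(B)A)$.
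\end{itemize}
We call $L$ the \emph{Liouvillean}. The system is \emph{clustering} if $U_a\to E_\Omega$ weakly as $|a|\to\infty$, where $E_\Omega$ is the projection onto $\C\Omega$.
\end{definition}

The KMS condition implies that $\Omega$ is separating for $\cM=\cD''$, with modular operator $e^{-\beta L}$; see \cite[Section 5.3.1]{BR}. In particular $\cM\Omega\subseteq D(e^{-\beta L/2})$. We write
\[
(A|B)=\langle A\Omega,e^{-\beta L/2}B\Omega\rangle,\qquad B_\psi=\int\psi(t)\alpha_t(B)\,dt .
\]

\begin{assump}\label{ass}
For all $A,B\in\cD$ there is a constant $C$ such that the following hold.
\begin{itemize}
\item[(i)] For $|t|\ge1$ and $|a|\le|t|^{1/2}$,
\[
|\omega(A\,\alpha_t(\tau_aB-B))|\le C|a|\,|t|^{-1/2}.
\]
\item[(ii)] For $T\ge1$ and every bounded measurable $\psi$ supported in $[-T,T]$,
\[
\Big|\int t\,\psi(t)\,\big(A\big|\alpha_t(\tau_1B-B)\big)\,dt\Big|\le C\|\psi\|_{L^1}+C\sqrt T\big(\|B_\psi\Omega\|+\|(B_\psi)^*\Omega\|\big).
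\]
\end{itemize}
\end{assump}

\subsection{Saturation}
\begin{lemma}[Saturation Lemma]\label{lem:sat}
Suppose that a clustering thermal system satisfies Assumption~\ref{ass}(i). Then $e^{itL}\to E_\Omega$ weakly as $|t|\to\infty$.

Moreover, let $A,B\in\cD$ satisfy $\omega(A)=\omega(B)=0$, and suppose that $\omega(A\tau_a(A^*))$ and $\omega(B^*\tau_a(B))$ are integrable in $a$. Then $|\omega(A\alpha_t(B))|\le C|t|^{-1/4}$ for $|t|\ge1$.
\end{lemma}

\begin{proof}
Let $S$ be a weak limit point of $e^{itL}$ as $|t|\to\infty$. By (i) and the cyclicity of $\Omega$, we have $SU_a=S$ for every $a$. Letting $a\to\infty$ gives $S=SE_\Omega=E_\Omega$. The first claim follows by weak compactness.

For the second claim put $M_s=s^{-1}\int_0^sU_a\,da$. The integrability hypothesis gives $\|M_sA^*\Omega\|^2+\|M_sB\Omega\|^2\le C/s$. Hence
\[
\langle M_sA^*\Omega,e^{itL}M_sB\Omega\rangle=s^{-2}\int_0^s\!\!\int_0^s\omega(A\,\alpha_t\tau_{a-b}(B))\,da\,db
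\]
is $O(1/s)$. By (i), it differs from $\omega(A\alpha_t(B))$ by at most $Cs|t|^{-1/2}$ when $s\le|t|^{1/2}$. Take $s=|t|^{1/4}$.
\end{proof}

\subsection{Absolute Continuity of the Spectrum}
\begin{theorem}\label{thm:ac}
If a clustering thermal system satisfies Assumption~\ref{ass}, then the restriction of $L$ to $\Omega^\perp$ has purely absolutely continuous spectrum.
\end{theorem}

\begin{proof}
Fix $X\in\cD$ and set $B=\tau_1X-X$ and $A=\tau_1B-B$. Since $B^*=\tau_1X^*-X^*$, part (i) of the assumption gives
\[
|\langle B\Omega,e^{itL}B\Omega\rangle|+|\langle B^*\Omega,e^{itL}B^*\Omega\rangle|\le C(1+|t|)^{-1/2}.
\]
By Young's inequality for convolutions, every bounded $\psi$ supported in $[-T,T]$, $T\geq 1$, satisfies
\begin{equation}\label{eq:young}
\|B_\psi\Omega\|^2+\|(B_\psi)^*\Omega\|^2\le C\sqrt T\,\|\psi\|_{L^2}^2 .
\end{equation}

Let $\nu$ be the spectral measure of $L$ for the vector $A\Omega$, and set
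\[
G(t)=(A|\alpha_t(A))=\int e^{it\lambda}e^{-\beta\lambda/2}\,\nu(d\lambda).
\]
Apply part (ii) with $\psi(t)=\operatorname{sgn}(t)\overline{G(t)}\,\mathbf 1_{\{T/2<|t|\le T\}}$. Using \eqref{eq:young} we find
\[
\tfrac T2\|\psi\|_{L^2}^2\le C\big(T^{1/2}+T^{3/4}\big)\|\psi\|_{L^2},\qquad\text{so that}\qquad\int_{T/2<|t|\le T}|G|^2\,dt\le CT^{-1/2}.
\]
Summing over dyadic $T$ shows that $G\in L^2(\R)$. Hence the finite measure $e^{-\beta\lambda/2}\nu(d\lambda)$ is absolutely continuous, and so is $\nu$.

Thus $A\Omega=(U_1-1)^2X\Omega$ belongs to the absolutely continuous subspace of $L$. This subspace is closed, so it contains the closure of the range of $(U_1-1)^2$. The latter operator is normal, and by clustering its kernel is $\C\Omega$. Its range is therefore dense in $\Omega^\perp$.
\end{proof}

\section{Applications to Return to Equilibrium}\label{sec:app}

The passage from mixing to relaxation is standard \cite{Rob,JP}. We include it for completeness.

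\begin{corollary}\label{cor:rte}
Suppose that a clustering thermal system satisfies Assumption~\ref{ass}(i).
\begin{itemize}
\item[(i)] For every normal state $\sigma$ on $\cM$ and every $B\in\cM$, we have $\sigma(\alpha_t(B))\to\omega(B)$ as $|t|\to\infty$.
\item[(ii)] If $\cM\ne\C1$, then $\cM$ is a factor of type $\mathrm{III}_1$ and the spectrum of $L$ is $\R$.
\end{itemize}
\end{corollary}

\begin{proof}
For $Y$ in the commutant $\cM'$, Lemma~\ref{lem:sat} gives
\[
\langle Y\Omega,\alpha_t(B)Y\Omega\rangle=\langle Y^*Y\Omega,e^{itL}B\Omega\rangle\to\|Y\Omega\|^2\omega(B).
\]
Since $\Omega$ is separating, $\cM'\Omega$ is dense. Every normal state is a norm convergent sum of vector functionals, so (i) follows.

By (i), the modular group of $\omega$ fixes only the scalars. A von Neumann algebra other than $\C1$ that has a faithful normal state with this property is a factor of type $\mathrm{III}_1$ \cite{Lon}. Each of its modular operators then has spectrum $[0,\infty)$.
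\end{proof}

\section{The $P(\phi)_2$ Model}\label{sec:model}

Fix $m>0$, $\beta>0$ and a nonconstant real polynomial $P$ that is bounded below. We prove estimates on the circle $\TT_\ell=\R/\ell\Z$, uniformly in $\ell$, and then let $\ell\to\infty$. Test functions are real and smooth. A function in $C_c^\infty(\R)$ is viewed as a function on $\TT_\ell$ when $\ell$ is large. We write $(u,w)=\int uw$, and $\|\cdot\|_2$ denotes the Hilbert--Schmidt norm.

\subsection{Mathematical Formulation}
Let $\mu=(m^2-\partial_x^2)^{1/2}$ on $\TT_\ell$. The Fock space $\cF$ is the $L^2$ space of the centered Gaussian measure with covariance $(2\mu)^{-1}$. The field $\phi(u)$ acts by multiplication, its conjugate momentum is $\pi(w)=-i\partial_w+i\phi(\mu w)$, and $H_0=d\Gamma(\mu)$. With Fock normal ordering, set
\[
H_0(f)=\tfrac12\int f\,\wick{\pi^2+\phi'^2+m^2\phi^2}\,dx,\qquad J(g)=-\int g\,\wick{\pi\phi'}\,dx .
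\]
Then $H_0(1)=H_0$, and $\tau_a(X)=e^{-iaJ(1)}Xe^{iaJ(1)}$ is translation by $a$.

For a polynomial $Q$ let $V_Q(f)=\int f\,\wick{Q(\phi)}\,dx$. Here the Wick ordering is taken with respect to the covariance $(m^2-\Delta)^{-1}$ on the plane, so that the interaction does not depend on $\ell$. It differs from Fock ordering by the substitution $Q\mapsto\exp(\frac{c_\ell}2\frac{d^2}{dy^2})Q$, where the constants $c_\ell$ are bounded for $\ell\ge1$. The smeared energy density is
\[
K(f)=H_0(f)+V_P(f).
\]
For an open arc $I$, let $\cR(I)$ be the von Neumann algebra generated by the Weyl operators $e^{i(\phi(u)+\pi(w))}$ with $u,w$ supported in $I$.

We use the following classical facts. See \cite{SH,GJ,Sim} for (a)--(c) and \cite{HK,KL,GeJ} for (d).

\begin{proposition}\label{prop:known}
Let $\ell>0$.
\begin{itemize}
\item[(a)] $V_Q(f)\in L^p$ for all $p<\infty$. If $Q$ is bounded below and $f\ge0$, then $H_0+V_Q(f)$ is bounded below and essentially self-adjoint on $D(H_0)\cap D(V_Q(f))$.
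\item[(b)] Let $H=H_\ell$ be the closure of $K(1)$. It commutes with translations, $e^{-sH}$ is trace class for $s>0$, the lowest eigenvalue is simple, and every eigenvector lies in $L^p$ for all $p<\infty$.
\item[(c)] (Finite propagation speed.) Put $W(u)=e^{i\phi(u)}$, $\alpha_t(X)=e^{itH}Xe^{-itH}$ and $W(t,u)=\alpha_t(W(u))$. If $\supp u\subseteq[-r,r]$ and $r+|t|<R<\ell/2$, then $W(t,u)\in\cR((-R,R))$.
\item[(d)] (Feynman--Kac formula.) Let $\E_{b,\ell}$ be the Gaussian expectation with covariance $(m^2-\Delta)^{-1}$ on $\TT_b\times\TT_\ell$, and let $\mathcal V=\iint\wick{P(\phi)}$. If $F$ is a bounded function of the field in a slab $[0,r]\times\TT_\ell$ with $r<b$, then
\[
\Tr(e^{-bH_0})\,\E_{b,\ell}[Fe^{-\mathcal V}]=\Tr(T_Fe^{-(b-r)H}),
\]
where $T_F$ is a bounded operator that does not depend on $b$. A function of the field at a single time acts by multiplication, the function $1$ on a slab of width $r$ gives $e^{-rH}$, and the operators of consecutive slabs compose.
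\end{itemize}
\end{proposition}

Let $\rho=e^{-\beta H}/\Tr e^{-\beta H}$ and $\omega_\ell=\Tr(\rho\,\cdot\,)$. A \emph{monomial} is a product $W(t_1,u_1)\cdots W(t_n,u_n)$ with $u_j\in C_c^\infty(\R)$. Let $\cD$ be the $*$-algebra of formal linear combinations of monomials, with $W(t,u)^*=W(t,u)^{-1}=W(t,-u)$. Each element of $\cD$ defines a bounded operator on $\cF$ for all large $\ell$. The next statement is proved in Appendix~\ref{app:limit}.

\begin{proposition}\label{prop:limit}
The limit $\omega(A)=\lim_{\ell\to\infty}\omega_\ell(A)$ exists for every $A\in\cD$, and its GNS representation is a clustering thermal system. The truncated spatial correlations of the time zero operators $W(u)$ decay exponentially. Moreover,
\begin{equation}\label{eq:symlimit}
(A|B)=\lim_{\ell\to\infty}\Tr(\rho^{1/2}A^*\rho^{1/2}B),\qquad A,B\in\cD .
\end{equation}
\end{proposition}

The imaginary time correlations of $\omega$ are those of the Euclidean $P(\phi)_2$ measure on the cylinder $\TT_\beta\times\R$. This system is therefore the thermal $P(\phi)_2$ model of \cite{HK,GeJ,JR}, in the form given by the reconstruction theorem of Klein and Landau \cite{KL}.

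\subsection{Statement of the Main Result}
\begin{theorem}\label{thm:main}
For every $m>0$, every $\beta>0$ and every nonconstant polynomial $P$ that is bounded below, the thermal $P(\phi)_2$ model has the following properties.
\begin{itemize}
\item[(i)] Zero is a simple eigenvalue of the Liouvillean $L$. On $\Omega^\perp$ the spectrum of $L$ is purely absolutely continuous and equal to $\R$.
\item[(ii)] For every normal state $\sigma$ on $\cM$ and all $A,B\in\cM$,
\[
\sigma(\alpha_t(B))\to\omega(B)\quad\text{and}\quad\omega(A\alpha_t(B))\to\omega(A)\omega(B)\qquad\text{as }|t|\to\infty .
\]
\item[(iii)] For $u,v\in C_c^\infty(\R)$ there is a constant $C$ such that
\[
\big|\omega(W(u)W(t,v))-\omega(W(u))\,\omega(W(v))\big|\le C(1+|t|)^{-1/4}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
We do not claim that the exponent $1/4$ is optimal. The theorem does not address initial states that fail to be normal, such as those with a different energy density. The restriction to one space dimension enters through Lemma~\ref{lem:cost}, whose right side would be $CR^d$ in dimension $d$.
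\end{remark}

\subsection{Proof of the Main Result}
Let $\cQ=D(|H|^{1/2})$ be the form domain of $H$, so that $\cQ\subseteq\cF\subseteq\cQ^*$. We first collect the a priori bounds, which are proved in Appendix~\ref{app:apriori}.

\begin{proposition}\label{prop:apriori}
Let $\ell\ge1$. The constants $b$ and $C$ below do not depend on $\ell$.
\begin{itemize}
\item[(i)] We have $H_0+\ell\le2(H+b\ell)$ and $\omega_\ell(H+b\ell)\le C\ell$. For each $Q$ with $\deg Q\le\deg P$ we have $\pm V_Q(1)\le C(H+b\ell)$.
\item[(ii)] $K(f)$ and $J(g)$ are bounded from $\cQ$ to $\cQ^*$, the fields $\phi(w)$ and $\pi(w)$ are bounded from $\cQ$ to $\cF$, and $W(t,u)$ is bounded on $\cQ$ and on $\cQ^*$. Moreover,
\begin{equation}\label{eq:conj}
\begin{aligned}
W(u)^*K(f)W(u)&=K(f)+\pi(fu)+\tfrac12(u,fu),\\
W(u)^*J(g)W(u)&=J(g)+\phi((gu)').
\end{aligned}
\end{equation}
\item[(iii)] $K(f)$ and $J(g)$ map eigenvectors of $H$ into $\cF$. Interpret $\langle\psi_1,[X,Y]\psi_2\rangle$ as $\langle X\psi_1,Y\psi_2\rangle-\langle Y\psi_1,X\psi_2\rangle$. Then, between eigenvectors,
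\begin{align}
i[H,K(f)]&=J(f'),\label{eq:cont}\\
i[J(f'),K(f)]&=H_0(f'^2-ff'')+V_P((ff')')+V_{P_1}(ff'')+c(f),\label{eq:double}
\end{align}
where $P_1(y)=m^2y^2+P''(y)/4\pi$ and $c(f)$ is a number with $|c(f)|\le C\|f'\|_{H^2}^2$.
\item[(iv)] For every monomial $X$, every $w\in C_c^\infty(\R)$ and all large $\ell$,
\[
\|\phi(w)X\rho^{1/2}\|_2+\|\pi(w)X\rho^{1/2}\|_2\le C,
\]
with $C$ locally uniform in the times that occur in $X$.
\end{itemize}
\end{proposition}

Fix $\chi\in C_c^\infty((-2,2))$ with $\chi(x)=x$ on $[-1,1]$. For $R\ge1$ and $\ell>4R$ set
\[
f_R(x)=R\chi(x/R),\qquad K_R=K(f_R).
\]
For $B\in\cD$ we define, as bounded maps from $\cQ$ to $\cQ^*$,
\[
\delta B=i[K_R,B],\qquad\dot B=i[H,B],\qquad\partial B=-i[J(1),B].
\]
In the weak sense $\frac{d}{da}\tau_aB=\tau_a\partial B$. Since $\rho^{1/2}$ is trace class from $\cQ^*$ to $\cQ$, the traces below are well defined and cyclic.

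The theorem rests on two scaling lemmata. The first is the rigorous form of \eqref{eq:scaling}. The second bounds the Wigner--Yanase skew information \cite{WY} of the localized boost.

\begin{lemma}\label{lem:bracket}
For each $B\in\cD$ there are constants $r\geq 1$ and $C$ such that, whenever $R\ge r+|t|+|a|$ and $\ell$ is large,
\begin{gather}
\delta(\alpha_t\tau_aB)=\alpha_t\tau_a(\delta B+a\dot B+t\,\partial B),\label{eq:bracket}\\
\|(\delta B)\rho^{1/2}\|_2+\|\dot B\rho^{1/2}\|_2+\|(\partial B)\rho^{1/2}\|_2\le C.\label{eq:local}
\end{gather}
\end{lemma}

\begin{lemma}\label{lem:cost}
There is a constant $C$ such that $\|[K_R,\rho^{1/2}]\|_2^2\le CR$ for all $R\ge1$ and $\ell>4R$.
\end{lemma}

We first deduce the theorem from these lemmata.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We verify Assumption~\ref{ass}. Fix $A,B\in\cD$, and let $r$ serve for both $A^*$ and $B$ in Lemma~\ref{lem:bracket}. Let $T\ge1$, $|t|\le T$ and $|a|\le\sqrt T$. Put
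\[
R=r+2T,\qquad Y=\alpha_t\tau_aB,\qquad Z=i[K_R,\rho^{1/2}].
\]
By Lemma~\ref{lem:cost} we have $\|Z\|_2\le C\sqrt T$. By Lemma~\ref{lem:bracket} and the invariance of $\rho$,
\begin{equation}\label{eq:split}
\delta Y=t\,\frac{dY}{da}+N,\qquad\|N\rho^{1/2}\|_2\le C(1+|a|).
\end{equation}

Cyclicity of the trace gives
\[
\Tr(\rho A\,\delta Y)=-\Tr(\rho\,(\delta A)Y)-\Tr\big((Z\rho^{1/2}+\rho^{1/2}Z)AY\big).
\]
Since $(\delta A)^*=\delta(A^*)$, the first term on the right is bounded by $\|\delta(A^*)\rho^{1/2}\|_2\|B\|\le C$. The second is bounded by $2\|Z\|_2\|A\|\|B\|$. Together with \eqref{eq:split}, this yields
\[
|t|\,\Big|\frac d{da}\,\omega_\ell(A\,\alpha_t\tau_aB)\Big|\le C\sqrt T .
\]
Take $T=|t|$, integrate in $a$, and let $\ell\to\infty$. This proves Assumption~\ref{ass}(i).

In the same way,
\begin{multline*}
\Tr(\rho^{1/2}A^*\rho^{1/2}\,\delta Y)=-\Tr(\rho^{1/2}\delta(A^*)\rho^{1/2}Y)\\
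-\Tr(ZA^*\rho^{1/2}Y)-\Tr(\rho^{1/2}A^*ZY).
\end{multline*}
Insert \eqref{eq:split}, multiply by $\psi(t)$, and integrate over $|t|\le T$ and $0\le a\le1$. The term containing $N$ and the first term on the right contribute at most $C\|\psi\|_{L^1}$. In the last two terms we integrate in $t$ first, which replaces $Y$ by $\tau_aB_\psi$. As $\rho$ is translation invariant, we obtain
\begin{multline*}
\Big|\int t\,\psi(t)\Tr\big(\rho^{1/2}A^*\rho^{1/2}\alpha_t(\tau_1B-B)\big)\,dt\Big|\\
\le C\|\psi\|_{L^1}+\|Z\|_2\|A\|\big(\|(B_\psi)^*\rho^{1/2}\|_2+\|B_\psi\rho^{1/2}\|_2\big).
\end{multline*}
Proposition~\ref{prop:limit} and dominated convergence allow us to let $\ell\to\infty$. This proves Assumption~\ref{ass}(ii).

The law of a nonzero time zero field $\phi(u)$ is not a point mass, since the cylinder measure is locally absolutely continuous with respect to a Gaussian one. Hence $\cM\ne\C1$. All the claims now follow from Proposition~\ref{prop:limit}, Lemma~\ref{lem:sat}, Theorem~\ref{thm:ac} and Corollary~\ref{cor:rte}.
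\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bracket}]
Eigenvectors of $H$ span a dense subspace of $\cQ$. Hence \eqref{eq:cont} integrates to
\[
\alpha_{-t}(K_R)=K_R-\int_0^t\alpha_{-s}(J(f_R'))\,ds
\]
as forms on $\cQ$. Consequently
\begin{equation}\label{eq:duhamel}
\delta W(t,u)=\alpha_t(\delta W(u))-\int_0^t\alpha_{t-s}\big(i[J(f_R'),W(s,u)]\big)\,ds .
\end{equation}

Suppose that $\supp u\subseteq[-r_0,r_0]$ with $r_0+|t|<R$. The function $g=1-f_R'$ vanishes on $I=(-R,R)$. Weyl operators localized in $I$ preserve $D(H_0)$ and shift the fields only within $I$, so they commute with $J(g)$. Thus, for eigenvectors $\psi_1,\psi_2$ of $H$, the identity
\[
\langle J(g)\psi_1,X\psi_2\rangle=\langle\psi_1,XJ(g)\psi_2\rangle
\]
holds when $X$ is such a Weyl operator. By linearity and weak continuity it holds for all $X\in\cR(I)$. By Proposition~\ref{prop:known}(c), it applies to $X=W(s,u)$ for $|s|\le|t|$. We may therefore replace $J(f_R')$ by $J(1)$ in \eqref{eq:duhamel}. Since $J(1)$ commutes with $H$, we get
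\[
\delta W(t,u)=\alpha_t(\delta W(u))+t\,\partial W(t,u).
\]
Combining this with \eqref{eq:conj},
\begin{align*}
\delta W(t,u)&=iW(t,u)\,\alpha_t\big(\pi(xu)+\tfrac12(u,xu)-t\phi(u')\big),\\
\dot W(t,u)&=iW(t,u)\,\alpha_t\big(\pi(u)+\tfrac12(u,u)\big),\\
\partial W(t,u)&=-iW(t,u)\,\alpha_t(\phi(u')).
\end{align*}

The right sides do not depend on $R$. They give \eqref{eq:bracket} for each factor occurring in $B$, once $r$ is large, and the general case follows from the Leibniz rule. The same rule expresses $\delta B$, $\dot B$ and $\partial B$ as finite linear combinations of terms $X_1\alpha_s(\Theta)X_2$, where $X_1,X_2$ are monomials and $\Theta$ is $\phi(w)$, $\pi(w)$ or $1$. Since
\[
\|X_1\alpha_s(\Theta)X_2\rho^{1/2}\|_2=\|\Theta\,\alpha_{-s}(X_2)\rho^{1/2}\|_2,
\]
the bound \eqref{eq:local} follows from Proposition~\ref{prop:apriori}(iv).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
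Write $f=f_R$. Let $(\psi_j)$ be an orthonormal basis of joint eigenvectors of $H$ and $J(1)$, with $H\psi_j=E_j\psi_j$ and $\rho\psi_j=p_j\psi_j$. Set $K_{kj}=\langle\psi_k,K_R\psi_j\rangle$. The Cauchy--Schwarz inequality gives $(\sqrt p-\sqrt q)^2\le\frac14(p-q)\log(p/q)$. Therefore
\[
\|[K_R,\rho^{1/2}]\|_2^2\le\frac\beta4\sum_{j,k}(p_j-p_k)(E_k-E_j)|K_{kj}|^2=\frac\beta2\sum_jp_j\sum_k(E_k-E_j)|K_{kj}|^2 .
\]
The rearrangement is legitimate because the negative terms in the last expression are summable. Indeed, for fixed $\ell$ and $R$, the form bound on $K_R$ shows that $\sum_{k:E_k<E_j}|K_{kj}|^2=O(1+E_j^2)$.

By \eqref{eq:cont} we have $\langle\psi_k,J(f')\psi_j\rangle=i(E_k-E_j)K_{kj}$. Parseval's identity then yields
\[
\|[K_R,\rho^{1/2}]\|_2^2\le\frac\beta4\sum_jp_j\langle\psi_j,i[J(f'),K(f)]\psi_j\rangle .
\]
Now insert \eqref{eq:double}. Each $\psi_j$ defines a translation invariant state, so each test function may be replaced by its mean over $\TT_\ell$. Since $\int(ff')'=0$ and $\int ff''=-\int f'^2$, the last sum equals
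\[
\frac{\|f'\|_{L^2}^2}{\ell}\;\omega_\ell\big(2H_0-V_{P_1}(1)\big)+c(f).
\]
By Proposition~\ref{prop:apriori}(i) and (iii), this is at most $C\|f_R'\|_{H^2}^2\le CR$.
\end{proof}

\appendix

\section{A Priori Estimates}\label{app:apriori}

Here we prove Proposition~\ref{prop:apriori}. In the vacuum setting, identities of the type \eqref{eq:cont} go back to \cite{CJ,Ros}.

\subsection{The Quadratic Terms}
Expand $H_0(f)$ and $J(f)$ in creation and annihilation operators, with $\hat f(q)=\int fe^{-iqx}dx$ and $\mu_k=(m^2+k^2)^{1/2}$.

The number conserving parts have the form $d\Gamma(S)$, where $S$ is symmetric with kernel bounded by $C\ell^{-1}|\hat f(k-k')|(\mu_k\mu_{k'})^{1/2}$. Thus $S\mu^{-1}$ and $\mu^{-1/2}S\mu^{-1/2}$ are bounded, and $d\Gamma(S)$ is bounded relative to $H_0$.

Up to sign, the coefficients of $a_k^*a_{k'}^*$ are $\hat f(k+k')/(4\ell\sqrt{\mu_k\mu_{k'}})$ times
\[
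\mu_k\mu_{k'}+kk'-m^2=m^2(\cosh(\theta+\theta')-1)\quad\text{or}\quad\mu_kk'+\mu_{k'}k=m^2\sinh(\theta+\theta'),
\]
where $k=m\sinh\theta$ and $k'=m\sinh\theta'$. Since $|k+k'|\ge2m|\sinh\frac{\theta+\theta'}2|$, both expressions are bounded by $m^2+(k+k')^2$. Also $\ell^{-1}\sum_k(\mu_k\mu_{q-k})^{-1}\le\ell^{-1}\sum_k\mu_k^{-2}\le C$. The coefficients are therefore square summable, and
\begin{equation}\label{eq:pair}
\|H_0(f)1\|+\|J(f)1\|\le C\|f\|_{H^2}\qquad\text{uniformly in }\ell\ge1 .
\end{equation}
Here $1$ is the Fock vacuum. It follows that $H_0(f)$ and $J(f)$ are bounded relative to $H_0+1$, both as operators and as forms.

\subsection{A Core}
Let $\cC$ be the span of the vectors $W(u)1$ with $u\in C^\infty(\TT_\ell)$. It is dense in $L^4$ and invariant under $e^{-sH_0}$, so it is a core for the generator of this semigroup on $L^4$, and likewise on $L^2$.

Let $H\psi=E\psi$. By Proposition~\ref{prop:known}, $(E-V_P(1))\psi\in L^4$. Testing against $\cC$ shows that $\psi=(H_0+1)^{-1}(E+1-V_P(1))\psi$, so $\psi$ is in the $L^4$ domain of $H_0$. Hence every eigenvector is a limit of elements of $\cC$ in the norm
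\begin{equation}\label{eq:norm}
\|\psi\|_{L^4}+\|H_0\psi\|_{L^2}.
\end{equation}
The operators $H_0(f)$, $J(g)$ and $V_Q(f)$ are continuous from this norm to $\cF$. In particular $\cC$ is a core for $H$. It thus suffices to prove the form bounds and the identities \eqref{eq:conj}--\eqref{eq:double} on $\cC$.

\subsection{Proof of (i) and (ii)}
For $s>0$ and $\ell\ge1$ we have
\[
\log\Tr e^{-sH_0}=-\sum_k\log(1-e^{-s\mu_k})\le C_s\ell .
\]
Apply Proposition~\ref{prop:known}(d) on $\TT_1\times\TT_\ell$ in both directions. This gives
\[
\Tr e^{-H_\ell}\le e^{C\ell}\Tr e^{-\ell H_1}\le e^{C\ell}(\Tr e^{-H_1})^\ell,
\]
so that $H_\ell\ge-C\ell$. The same bound holds with $P$ replaced by $2P$, or by $P\pm\varepsilon Q$ for small $\varepsilon$. This proves the form bounds in (i). By convexity of the logarithm of the partition function,
\[
\tfrac\beta2\,\omega_\ell(H)\le\log\Tr e^{-\beta H/2}-\log\Tr e^{-\beta H}.
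\]
The right side is at most $C\ell$, because $H\ge\frac12H_0-b\ell$ and $\langle1,H1\rangle\le C\ell$. This completes (i).

For small $\varepsilon$, the operator $H\pm\varepsilon V_P(f)=H_0+V_P(1\pm\varepsilon f)$ is bounded below. Hence $V_P(f)$ is a bounded form on $\cQ$. Since $\cQ\subseteq D(H_0^{1/2})$, the claims on $K(f)$, $J(g)$, $\phi(w)$ and $\pi(w)$ follow. Conjugation by $W(u)$ fixes $\phi$ and replaces $\pi$ by $\pi+u$, which gives \eqref{eq:conj} on $\cC$. The case $f=1$ shows that $W(u)$ is bounded on $\cQ$, and by duality on $\cQ^*$. This proves (ii).

\subsection{Proof of (iii)}
By Wick's theorem, the commutator of two normal ordered quadratic expressions is the normal ordered classical bracket plus its vacuum expectation. The contractions converge by \eqref{eq:pair}. From the free field equation and the relations $i[J(g),\phi]=-g\phi'$ and $i[J(g),\pi]=-(g\pi)'$, we obtain
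\begin{equation}\label{eq:free}
\begin{aligned}
i[H_0,H_0(f)]&=J(f'),\\
i[J(f'),H_0(f)]&=H_0(f'^2-ff'')+m^2\!\int ff''\,\wick{\phi^2}+c_0(f).
\end{aligned}
\end{equation}
The vector $J(f')1=iH_0H_0(f)1$ lies in the two particle space, where $H_0\ge2m$. Therefore
\[
0\le c_0(f)=2\|H_0^{-1/2}J(f')1\|^2\le C\|f'\|_{H^2}^2 .
\]
Changing the ordering of $\phi^2$ in \eqref{eq:free} to the planar one adds a constant of size at most $C\|f'\|_{L^2}^2$.

We turn to the interaction. Write $D=(2\mu)^{-1}$, and let $\E$ be the Gaussian expectation with covariance $D$. Take $\psi_j=W(u_j)1$ for $j=1,2$, and set
\[
z=u_2-u_1,\qquad\zeta=iDz,\qquad w=f(u_1+u_2).
\]
The function $H_0(f)1$ is real, $\pi(v)1=i\phi(\mu v)$, and $J(g)1=-i\int g\,\wick{(\mu\phi)\phi'}$. Hence, for real $F\in L^2$, the shift $\pi\mapsto\pi+u_j$ gives
\begin{align*}
\langle\psi_1,i[H_0(f),F]\psi_2\rangle&=\E\big[Fe^{i\phi(z)}\big(\phi(\mu w)-\tfrac i2(w,z)\big)\big],\\
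\langle\psi_1,i[J(g),F]\psi_2\rangle&=-\E\Big[Fe^{i\phi(z)}\Big(2\!\int g\,\wick{(\mu\phi)\phi'}+i\phi((gz)')\Big)\Big].
\end{align*}
Choose the Fock ordered exponential $F=\wick{e^{\phi(\eta)}}$ with $\eta$ smooth. Then
\[
\langle\psi_1,F\psi_2\rangle=e^{(\eta,\zeta)}\langle\psi_1,\psi_2\rangle .
\]
Against the normalized weight $Fe^{i\phi(z)}$, the mean of a Wick polynomial is its value at $\phi=D\eta+\zeta$. The two formulas become
\begin{align*}
\langle\psi_1,i[H_0(f),F]\psi_2\rangle&=\tfrac12(w,\eta)\,\langle\psi_1,F\psi_2\rangle,\\
\langle\psi_1,i[J(g),F]\psi_2\rangle&=-\big((g\eta,\zeta')+\tfrac12(\eta,\Gamma\eta)\big)\langle\psi_1,F\psi_2\rangle,
\end{align*}
where $\Gamma$ has kernel $(g(x)-g(y))D'(x-y)$. The kernel of $D$ is the periodization of $K_0(m|x|)/2\pi$, with $K_0$ the Bessel function. So $D'(x)=-1/(2\pi x)+O(1)$ near zero, and $\Gamma$ is continuous with $\Gamma(x,x)=-g'(x)/2\pi$.

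Now let $\eta$ be $\lambda$ times a mollifier centered at $x$. Compare powers of $\lambda$, integrate against a test function $h(x)$, and remove the mollifier. The smeared Wick powers converge in $L^2$, and we obtain
\begin{gather}
\langle\psi_1,i[H_0(f),V_P(h)]\psi_2\rangle=\tfrac12\langle\psi_1,V_{P'}(fh(u_1+u_2))\psi_2\rangle,\label{eq:int1}\\
i[J(g),V_P(h)]=V_P((gh)')+\tfrac1{4\pi}V_{P''}(hg')\quad\text{on }\cC.\label{eq:int2}
\end{gather}
These identities hold for either ordering, since the change of ordering commutes with differentiation of $P$.

The right side of \eqref{eq:int1} is symmetric in $f$ and $h$. Hence $[H_0,V_P(f)]+[V_P(1),H_0(f)]=0$. Multiplication operators commute, so \eqref{eq:cont} follows from the first line of \eqref{eq:free}. Adding the second line to \eqref{eq:int2}, with $g=f'$ and $h=f$, gives \eqref{eq:double}.

\subsection{Proof of (iv)}
The idea is to repeat the perturbation $X$ periodically around the circle, so that the extensive bound (i) can be used locally.

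Let $X=\prod_{k=1}^pW(t_k,u_k)$. By Proposition~\ref{prop:known}(c), there is an interval $I=(-R,R)$, independent of $\ell$, that contains $\supp w$ and such that each factor of $X$ lies in $\cR(I)$. Let $n=\lfloor\ell/3R\rfloor$ and $x_j=j\ell/n$ for $0\le j<n$. Set
\[
\tilde u_k=\sum_ju_k(\cdot-x_j),\qquad w_j=w(\cdot-x_j).
\]
The arcs $I+x_j$ are disjoint, so their algebras commute and
\[
\tilde X:=\prod_kW(t_k,\tilde u_k)=\prod_j\tau_{x_j}(X).
\]

Since $W(\mp v)^*H_0W(\mp v)\ge0$, we have $\pm\pi(v)\le H_0+\frac12(v,v)$. Also $(\tilde u_k,\tilde u_k)\le C\ell$. By \eqref{eq:conj} and (i),
\[
W(t_k,\tilde u_k)^*(H+b\ell)W(t_k,\tilde u_k)\le C(H+b\ell).
\]
The state $\sigma=\omega_\ell(\tilde X^*\cdot\tilde X)$ therefore satisfies $\sigma(H_0+\ell)\le C\ell$.

Next, $\pi(w_j)^2\le4a^*(h_j)a(h_j)+2\|h_j\|^2$ with $h_j=(\mu/2)^{1/2}w_j$. The $w_j$ are orthogonal, so $\sum_ja^*(h_j)a(h_j)\le\frac12(w,w)H_0$. Arguing in the same way for $\phi(w_j)$, with $h_j=(2\mu)^{-1/2}w_j$, we find
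\[
\sum_j\big(\phi(w_j)^2+\pi(w_j)^2\big)\le C(H_0+\ell).
\]
As $\sigma$ is invariant under translation by $\ell/n$, this gives $\sigma(\phi(w)^2+\pi(w)^2)\le C\ell/n\le C$.

Finally, the unitaries $\tau_{x_j}(X)$ with $j\ne0$ commute with $\cR(I)$. So $\sigma$ agrees with $\omega_\ell(X^*\cdot X)$ on $\cR(I)$, and in particular on the spectral projections of $\phi(w)$ and $\pi(w)$. This proves (iv). The constant depends on the times $t_k$ only through $R$.\qed

\section{The Thermodynamic Limit}\label{app:limit}

We prove Proposition~\ref{prop:limit} by H{\o}egh-Krohn's transfer operator argument \cite{HK}, applied with periodic boundary conditions. Fix $u_1,\dots,u_n$ and let
\[
G_\ell(t_1,\dots,t_n)=\omega_\ell(W(t_1,u_1)\cdots W(t_n,u_n)).
\]
By H\"older's inequality for traces, $G_\ell$ extends analytically to the tube $0<\operatorname{Im}t_1<\dots<\operatorname{Im}t_n<\beta$. It is continuous and bounded by one on the closure of this tube.

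At a purely imaginary point $is$ of the tube, Proposition~\ref{prop:known}(d) expresses $G_\ell(is)$ as the mean of $F=\prod_je^{i\phi(s_j,u_j)}$ in the interacting measure on $\TT_\beta\times\TT_\ell$. The function $F$ depends on the field in a spatial slab of some fixed width $r$. Apply (d) again with the two axes exchanged. If $\Psi$ is the normalized ground state of $H_\beta$ and $E$ is its energy, then
\begin{equation}\label{eq:transfer}
G_\ell(is)=\frac{\Tr(T_Fe^{-(\ell-r)H_\beta})}{\Tr e^{-\ell H_\beta}}\longrightarrow e^{rE}\langle\Psi,T_F\Psi\rangle .
\end{equation}
The limit is the mean of $F$ in the cylinder measure.

By Vitali's theorem, $G_\ell$ converges throughout the open tube. If $\hat h\in C_c^\infty(\R^n)$, then
\[
\int G_\ell(t)h(t)\,dt=\int G_\ell(t+is)h(t+is)\,dt,
\]
so $G_\ell$ also converges weakly on $\R^n$. By the formula for $\dot W(t,u)$ and Proposition~\ref{prop:apriori}(iv), the map
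\[
(t_1,\dots,t_n)\mapsto W(t_1,u_1)\cdots W(t_n,u_n)\rho^{1/2}
\]
is locally Lipschitz in Hilbert--Schmidt norm, uniformly in $\ell$. The convergence on $\R^n$ is therefore locally uniform.

This defines a state $\omega$ on $\cD$ that is invariant under $\alpha_t$ and $\tau_a$. In its GNS representation the $W(t,u)$ are unitary, and both groups are strongly continuous by \eqref{eq:local}. The functions $\omega_\ell(A^*\alpha_t(B))$ are uniformly bounded on the strip $0\le\operatorname{Im}t\le\beta$, are analytic inside it, and converge locally uniformly on its boundary. By the Poisson formula they converge on the whole strip. This gives the KMS condition and, at $t=i\beta/2$, the identity \eqref{eq:symlimit}.

It remains to prove clustering. Translate $u_{p+1},\dots,u_n$ by a large amount $a$. The limit in \eqref{eq:transfer} then contains the factor $e^{-d(H_\beta-E)}$ between the operators of two slabs, where $d=|a|-O(1)$ is their distance. Since $E$ is simple and isolated, the correlations at imaginary times factorize as $|a|\to\infty$, with an exponentially small error. The same computation applies when all $s_j=0$, and gives the stated decay for time zero operators.

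Repeating the argument with Vitali's theorem, now as $|a|\to\infty$, gives weak factorization at real times. The functions $\langle A^*\Omega,U_aB\Omega\rangle$ are equicontinuous in the times that occur in the monomials $A$ and $B$, by the Lipschitz bound above. Hence $\omega(A\tau_aB)\to\omega(A)\omega(B)$ for all $A,B\in\cD$, and $U_a\to E_\Omega$ weakly.\qed

\end{document}
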